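\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathbb{S}^{n-1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}_o}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}

\title{The infimum of the Laplace transform and the logarithmic Brunn-Minkowski inequality without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cordero-Erausquin, Fradelizi and Langharst removed the evenness assumption from an inequality of Nakamura and Tsuji by minimizing a Laplace transform. We show that this minimum has a general concavity property: for a product of log-concave functions, it is log-concave under independent dilations of the factors. It follows that the logarithmic Brunn-Minkowski and Minkowski inequalities hold, in every dimension, for all convex bodies with centroid at the origin. We find all equality cases, and so settle uniqueness in the logarithmic Minkowski problem for centered bodies. We also show that every log-concave density satisfies the dimensional Brunn-Minkowski inequality on convex bodies having a common barycenter.
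\end{abstract}

\section{Introduction and main results}

This paper is about the smallest value taken by the Laplace transform of a nonnegative function $g$ on $\R^n$,
\[
\I(g):=\inf_{\xi\in\R^n}Lg(\xi),\qquad Lg(\xi):=\int_{\R^n}g(x)\,e^{x\cdot\xi}\,dx .
\]
An integrable log-concave function is \emph{centered} if its barycenter is the origin. One always has $\I(g)\le\int g$, and equality holds for centered $g$, by Jensen's inequality. So $\I$ may be regarded as an extension of the integral from even functions to general ones. Our first result says that it is the right extension for questions about dilations.

\begin{thm}[Dilations and the Laplace transform]\label{t:dil}
Let $f_1,\dots,f_m$ be log-concave functions on $\R^n$, positive near the origin, with $\I(f_1\cdots f_m)<\infty$. Then
\[
(t_1,\dots,t_m)\longmapsto\inf_{\xi\in\R^n}\int_{\R^n}e^{x\cdot\xi}\prod_{i=1}^m f_i(e^{t_i}x)\,dx
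\]
is log-concave on $\R^m$.
\end{thm}

No symmetry is assumed. To explain the interest of this statement, we describe where $\I$ comes from, and then the geometric problem that it solves.

The Blaschke-Santal\'o inequality for symmetric convex bodies remains true for bodies with centroid at the origin. The same happens for its functional form \cite{AKM,Leh}. Nakamura and Tsuji \cite{NT} strengthened that form, for even functions, to a sharp bound on the Laplace transform, and Cordero-Erausquin, Fradelizi and Langharst \cite{CFL} showed that centering can again replace evenness. Their argument rests on a study of $g\mapsto\I(g)$: the Santal\'o point of a function is found by minimizing the Laplace transform of its polar. One would like to know how far this principle reaches. Does centering also replace symmetry in the logarithmic Brunn-Minkowski inequality?

Let $\K$ be the set of convex bodies in $\R^n$ containing the origin in their interior, and let $h_K$ be the support function of $K$. The Wulff shape of a positive continuous function $h$ on $\s$ is
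\[
[h]:=\{x\in\R^n\,;\ x\cdot\theta\le h(\theta)\ \text{ for all }\theta\in\s\}.
\]
For $K_0,K_1\in\K$ and $\lambda\in(0,1)$, put $K_\lambda:=[h_{K_0}^{1-\lambda}h_{K_1}^{\lambda}]$. This body is contained in $(1-\lambda)K_0+\lambda K_1$. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} conjectured that
\begin{equation}\label{eq:logBM}
\vol(K_\lambda)\ge\vol(K_0)^{1-\lambda}\,\vol(K_1)^{\lambda}
\end{equation}
for symmetric $K_0,K_1$, and proved it in the plane. A recent preprint of OpenAI \cite{OAI} proves it for symmetric bodies in every dimension. By work of Saroglou \cite{Sar}, this extends to all even log-concave measures and gives the (B)-conjecture, whose Gaussian case is due to Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}.

Inequality \eqref{eq:logBM} fails for general bodies in $\K$, already for two translates of an interval. It has been conjectured to hold when both bodies are \emph{centered}, meaning that their centroids are at the origin; see \cite{BK} and the survey \cite{Bor}. Without central symmetry, it was proved for bodies sharing $n$ independent hyperplane symmetries \cite{BK}, and in the plane for a position of the origin that depends on the pair \cite{XL}. We are not aware of an earlier proof of the centered conjecture.

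We show that no condition on the position is needed once the volume is replaced by $\I$. For $K\in\K$ and a log-concave $f$, positive near the origin, set
\[
\V_f(K):=\I(f\,1_K),\qquad \V(K):=\I(1_K).
\]

\begin{thm}\label{t:logBM}
For every such $f$, all $K_0,K_1\in\K$ and all $\lambda\in(0,1)$,
\begin{equation}\label{eq:main}
\V_f(K_\lambda)\ge\V_f(K_0)^{1-\lambda}\,\V_f(K_1)^{\lambda}.
\end{equation}
\end{thm}

We say that $K_0$ and $K_1$ have \emph{dilated summands} if there are a decomposition $\R^n=E_1\oplus\dots\oplus E_\ell$, with $\ell\ge1$, compact convex sets $A_j\subset E_j$ and numbers $c_j>0$ such that
\[
K_0=A_1+\dots+A_\ell,\qquad K_1=c_1A_1+\dots+c_\ell A_\ell .
\]

\begin{thm}[Equality cases]\label{t:eq}
For $f\equiv1$, equality holds in \eqref{eq:main} if and only if $K_0$ and $K_1$ have dilated summands.
\end{thm}

The centered conjecture follows, together with its equality cases. Below, $S_K$ is the surface area measure of $K$, so that $\frac1nh_K\,dS_K$ is its cone-volume measure.

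\begin{cor}\label{c:centered}
Centered convex bodies $K_0,K_1\subset\R^n$ satisfy \eqref{eq:logBM} and the logarithmic Minkowski inequality
\begin{equation}\label{eq:logM}
\int_{\s}\log\frac{h_{K_1}}{h_{K_0}}\;h_{K_0}\,dS_{K_0}\ \ge\ \vol(K_0)\,\log\frac{\vol(K_1)}{\vol(K_0)} .
\end{equation}
In each of them, equality holds if and only if $K_0$ and $K_1$ have dilated summands.
\end{cor}

When $K_0$ is a ball, \eqref{eq:logM} follows from the Blaschke-Santal\'o inequality at the centroid and Jensen's inequality; see \cite{GN}. The general case gives uniqueness in the $L_p$ Minkowski problem for $0\le p<1$, with no smoothness assumption.

\begin{cor}\label{c:unique}
Let $K_0,K_1$ be centered convex bodies with $h_{K_0}^{1-p}dS_{K_0}=h_{K_1}^{1-p}dS_{K_1}$. If $0<p<1$, then $K_0=K_1$. If $p=0$, then $K_0$ and $K_1$ have dilated summands and the same volume.
\end{cor}

The next consequence concerns a question of Gardner and Zvavitch \cite{GZ}. They asked whether the Gaussian measure is $1/n$-concave on convex sets containing the origin. This is false \cite{NTk}, but it holds for symmetric sets \cite{EM}. For even log-concave measures and symmetric sets, it follows from the symmetric case of \eqref{eq:logBM}, by \cite{LMNZ}. We can dispense with the symmetry of both the measure and the sets.

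\begin{cor}\label{c:GZ}
Let $\mu$ be a measure on $\R^n$ with a log-concave density. Let $K_0,K_1$ be convex bodies of positive measure such that the restrictions of $\mu$ to $K_0$ and to $K_1$ have the same barycenter. Then, for $\lambda\in(0,1)$,
\[
\mu\big((1-\lambda)K_0+\lambda K_1\big)^{1/n}\ge(1-\lambda)\,\mu(K_0)^{1/n}+\lambda\,\mu(K_1)^{1/n}.
\]
\end{cor}

Lastly, Theorem~\ref{t:dil} applies to the functionals studied in \cite{CFL}. Write $\tau_z\rho=\rho(\cdot-z)$, and $A^\circ$ for the polar of $A$.

\begin{cor}\label{c:sant}
Let $X_1,\dots,X_m$ be independent random vectors whose densities have Laplace transforms finite near the origin, and let $\rho_t$ be the density of $\sum e^{t_i}X_i$. For every $q<0$, the function $t\mapsto\sup_z\|L(\tau_z\rho_t)\|_{L^q(\R^n)}$ is log-convex on $\R^m$. Similarly, for convex bodies $A_1,\dots,A_m$, the function $t\mapsto\inf_z\vol\big((\sum e^{t_i}A_i-z)^\circ\big)$ is log-concave on $\R^m$.
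\end{cor}

A word on the proof and its sources. Differentiating $\log\I$ twice produces a variance from which the linear part has been removed, taken with respect to a centered measure. Centered measures are exactly those which have a moment map \cite{CK}, and we estimate this variance in the coordinates given by that map. Such coordinates were developed by Klartag \cite{Kl}, and led recently to sharp variance bounds for quadratic forms \cite{ChK,Let}. The scheme of Sections~\ref{ss:id} and~\ref{ss:conc} takes test functions in the range of a fourth-order operator and completes a square in the third derivatives. As we understand it, this is the scheme of \cite{OAI} in the even case, and we claim no credit for it. We use no statement from that preprint and give all computations. What is added here is the passage to arbitrary convex potentials through $\I$, and a rigidity estimate that survives approximation and yields the equality cases.

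\medskip
The sections are arranged as follows.
\begin{itemize}
\item Section~\ref{s:laplace} recalls what we need about $\I$ and computes the first variation of $\V$.
\item Section~\ref{s:moment} contains the main argument: concavity and rigidity for smooth potentials.
\item Section~\ref{s:proofs} deduces Theorems~\ref{t:dil}, \ref{t:logBM} and~\ref{t:eq} by approximation.
\item Section~\ref{s:appl} derives the corollaries and lists some questions.
\end{itemize}

\section{The infimum of the Laplace transform, continuity and first variation}\label{s:laplace}

\subsection{Log-concave functions}

The functional $\I$ is monotone, and for $a\in\R^n$ and $T\in GL_n(\R)$ it satisfies
\begin{equation}\label{eq:inv}
\I(g\,e^{a\cdot x})=\I(g),\qquad \I(g\circ T)=|\det T|^{-1}\I(g).
\end{equation}
Let $\mathcal C$ be the class of log-concave functions $g$ that are positive near the origin and have $\I(g)<\infty$. The following is contained in \cite[Section 2]{CFL}.

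\begin{fact}\label{f:cfl}
\begin{enumerate}
\item For $g\in\mathcal C$, the infimum $\I(g)$ is positive and is attained at exactly one point $\xi(g)$. This is the only $\xi$ for which $g\,e^{x\cdot\xi}$ is integrable and centered.
\item If $g_k,g\in\mathcal C$ and $g_k\to g$ almost everywhere, then $Lg_k\to Lg$ pointwise, $\I(g_k)\to\I(g)$ and $\xi(g_k)\to\xi(g)$.
\end{enumerate}
\end{fact}

We denote by $\mu_g$ the centered probability measure with density $g\,e^{x\cdot\xi(g)}/\I(g)$. In the situation of the second item, the densities of $\mu_{g_k}$ converge almost everywhere, and so their Laplace transforms converge too. Hence, when $g$ has compact support,
\begin{equation}\label{eq:mom}
\int\chi\,d\mu_{g_k}\longrightarrow\int\chi\,d\mu_g\quad\text{for every continuous $\chi$ of polynomial growth.}
\end{equation}

One more remark will be used twice. If $f$ is log-concave and positive near the origin, then $-\log f$ has a subgradient there. So $f e^{a\cdot x}$ is maximal at the origin for some $a$, and is then non-increasing along rays. By \eqref{eq:inv}, this change of $f$ does not affect $\I$.

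\subsection{Wulff shapes}

Let $K\in\K$ have gauge $\|\cdot\|_K$, and put $\xi_K=\xi(1_K)$. Define a measure $\pi_K$, carried by $\partial K^\circ$, by
\[
\int G\,d\pi_K:=\frac1{\V(K)}\int_KG\big(\nabla\|x\|_K\big)\,e^{\xi_K\cdot x/\|x\|_K}\,dx .
\]
Let $\nu_K$ be its image on $\s$ under $y\mapsto y/|y|$. A change of variables gives
\begin{equation}\label{eq:equiv}
\pi_{TK}=(T^{-\top})_\#\,\pi_K,\qquad T\in GL_n(\R).
\end{equation}
If $K$ is centered, then $\xi_K=0$, $\V(K)=\vol(K)$ and $d\nu_K=h_K\,dS_K/(n\vol(K))$. The next fact is a variant of Aleksandrov's variational lemma.

\begin{fact}\label{f:var}
Let $h>0$ and $\omega$ be continuous on $\s$, and let $K=[h]$. Then $\pi_K$ is the image of $\nu_K$ under $\theta\mapsto\theta/h(\theta)$, and
\begin{equation}\label{eq:supp}
K=\{x\,;\ x\cdot\theta\le h(\theta)\ \text{ for all }\theta\in\supp(\nu_K)\}.
\end{equation}
Moreover,
\begin{equation}\label{eq:first}
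\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\log\V\big([he^{\varepsilon\omega}]\big)=n\int\omega\,d\nu_K .
\end{equation}
\end{fact}

\begin{proof}
The gauge of $K^\varepsilon:=[he^{\varepsilon\omega}]$ is $\max_\theta e^{-\varepsilon\omega(\theta)}\,x\cdot\theta/h(\theta)$. If $\theta$ is a maximizer for $\varepsilon=0$, then $\theta/h(\theta)$ is a subgradient of $\|\cdot\|_K$ at $x$. So for almost every $x$ the maximizer $\theta(x)$ is unique, and $\nabla\|x\|_K=\theta(x)/h(\theta(x))$. This proves the first claim. Since $\theta(x)\in\supp(\nu_K)$ almost everywhere, restricting the maximum to this support does not change it, which gives \eqref{eq:supp}.

The function $\varepsilon\mapsto\log\|x\|_{K^\varepsilon}$ is $\|\omega\|_\infty$-Lipschitz. When the maximizer is unique, its derivative at $0$ is $-\omega(\theta(x))$. Polar coordinates and dominated convergence give
\[
L1_{K^\varepsilon}(\xi)=L1_K(\xi)+\varepsilon\, n\int_K\omega(\theta(x))\,e^{\xi\cdot x/\|x\|_K}\,dx+o(\varepsilon),
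\]
locally uniformly in $\xi$. Evaluate this at $\xi_K$ and at $\xi_{K^\varepsilon}$, which tends to $\xi_K$ by Fact~\ref{f:cfl}. We get matching upper and lower bounds for $\V(K^\varepsilon)$, and \eqref{eq:first} follows.
\end{proof}

\section{Moment maps}\label{s:moment}

Throughout this section, $g_1,\dots,g_m$ are smooth convex functions on $\R^n$ with bounded Hessians, and at least one of them is strongly convex. We fix real numbers $a_1,\dots,a_m$ and set
\[
V_t(x):=\sum_{i=1}^mg_i(e^{ta_i}x),\qquad J(t):=\log\I(e^{-V_t}),\qquad \mu_t:=\mu_{e^{-V_t}} .
\]
By the implicit function theorem, $\xi(e^{-V_t})$ is $C^1$ in $t$, and $J$ is $C^2$. Let $\Sigma_t$ be the covariance matrix of $\mu_t$, and put $M_t:=\frac12\Sigma_t'\,\Sigma_t^{-1}$. For matrices, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are the Hilbert-Schmidt product and norm, and $\|\cdot\|$ is the operator norm.

\begin{thm}\label{t:reg}
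For every $t$,
\begin{equation}\label{eq:conc}
J''(t)\le0 .
\end{equation}
Assume further that $\kappa^{-1}\id\le\Sigma_t\le\kappa\,\id$ and $\max_i|a_i|\le\kappa$. Then $|M_t|^2\le C\,(1+|J''(t)|)$. Moreover, for every $\varepsilon>0$ and every smooth $\chi$ with $|\nabla^2\chi|\le1$,
\begin{equation}\label{eq:rigid}
\Big|\frac d{dt}\int\chi\,d\mu_t-\int M_tx\cdot\nabla\chi\,d\mu_t\Big|\le\varepsilon+C_\varepsilon\,|J''(t)| .
\end{equation}
Here $C$ depends only on $(n,\kappa)$, and $C_\varepsilon$ only on $(n,\kappa,\varepsilon)$.
\end{thm}

In words, if $J$ is almost affine, then $\mu_t$ almost moves by linear maps.

Replacing the $g_i$ by dilates, we may take $t=0$. Write $\mu=\mu_0=e^{-V}dx$, and let $\E$ and $\|\cdot\|_r$ denote the integral and the $L^r$ norm for $\mu$. The function $V-V_0$ is affine, so
\begin{equation}\label{eq:hessV}
\nabla^2V=\sum_i\nabla^2g_i,\qquad \alpha\,\id\le\nabla^2V\le\beta\,\id\quad\text{for some }\alpha,\beta>0 .
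\end{equation}

\subsection{Two systems of coordinates}

Moment maps exist for all centered measures \cite{CK}. We need two-sided bounds on the Hessian, and a fixed point argument gives them directly.

\begin{lem}\label{l:moment}
There is a smooth function $\varphi$ with $\nabla\varphi(0)=0$ and $\beta^{-1}\id\le\nabla^2\varphi\le\alpha^{-1}\id$ such that $\nabla\varphi$ pushes $e^{-\varphi(z)}dz$ forward to $\mu$.
\end{lem}

\begin{proof}
We use Caffarelli's contraction theorem \cite{Caf00}. It says that the Brenier map from a probability density $e^{-U}$ with $\nabla^2U\le A\,\id$ to a probability density $e^{-W}$ with $\nabla^2W\ge a\,\id$ is $\sqrt{A/a}$-Lipschitz.

Let $\mathcal X$ be the set of $C^{1,1}$ functions that satisfy the stated Hessian bounds and vanish at $0$ together with their gradient. It is convex, and compact for local $C^1$ convergence. For $\varphi\in\mathcal X$, consider the Brenier map from $e^{-\varphi}/\int e^{-\varphi}$ to $\mu$. By the contraction theorem, applied to this map and to its inverse, it equals $\nabla\widetilde\varphi+b$ for a unique $\widetilde\varphi\in\mathcal X$ and $b\in\R^n$. The map $\varphi\mapsto\widetilde\varphi$ is continuous, by compactness and the uniqueness of Brenier maps. By Schauder's theorem it has a fixed point $\varphi$. There we have $b=0$, because $\int\nabla\varphi\,e^{-\varphi}=0$ and $\mu$ is centered.

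After adding a constant to $\varphi$, we have
\begin{equation}\label{eq:MA}
\det\nabla^2\varphi=e^{V(\nabla\varphi)-\varphi}.
\end{equation}
The right-hand side is positive and locally Lipschitz, and $\varphi$ is strongly convex. So $\varphi$ is smooth, by the interior $C^{2,\gamma}$ estimate \cite{Caf90} and Schauder theory.
\end{proof}

We identify $z$ with $x=\nabla\varphi(z)$, and put $H=\nabla^2\varphi(z)$. The symbols $\nabla$ and $\partial_i$ denote derivatives in $x$, while $D=H\nabla$ denotes the gradient in $z$. The tensor $\varphi_{ijk}=D_kH_{ij}$ is symmetric. Integration by parts in $z$ gives $\E[x\,\chi]=\E[D\chi]$ for smooth Lipschitz $\chi$. In particular, $\E H=\Sigma_0$, and
\begin{equation}\label{eq:stein}
\E[Ax\cdot\nabla g]=\E\langle AH,\nabla^2g\rangle
\end{equation}
for every matrix $A$ and every smooth $g$ with bounded Hessian.

Each system of coordinates has its own divergence. For a vector field $Y$, let
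\[
\delta Y:=\nabla V\cdot Y-\sum_i\partial_iY_i,\qquad \delta^*Y:=x\cdot Y-\sum_iD_iY_i .
\]
These are the adjoints of $\nabla$ and $D$ in $L^2(\mu)$, so $\delta^*Y=\delta(HY)$. For smooth compactly supported $Y,Y'$, two integrations by parts give the usual formulas
\begin{align}
\E[\delta Y\,\delta Y']&=\E\Big[\nabla^2V\,Y\cdot Y'+\sum_{i,k}\partial_kY_i\,\partial_iY'_k\Big],\label{eq:bx}\\
\E[\delta^*Y\,\delta^*Y']&=\E\Big[HY\cdot Y'+\sum_{i,k}D_kY_i\,D_iY'_k\Big].\label{eq:bz}
\end{align}

\subsection{Preliminary identities}\label{ss:id}

To a function $u\in C_c^\infty(\R^n)$ we attach
\[
B:=\nabla^2u,\qquad Q:=HB,\qquad S:=HBH,\qquad v_j:=\delta(Se_j),\qquad \psi_u:=\delta v .
\]
Thus, for every smooth $\chi$,
\begin{equation}\label{eq:psi}
\E[\psi_u\,\chi]=\E[v\cdot\nabla\chi]=\E\langle S,\nabla^2\chi\rangle .
\end{equation}
In particular, $\psi_u$ is orthogonal to affine functions.

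The field $v$ is a gradient in $z$. Indeed, writing $u_{klr}=\partial_k\partial_l\partial_ru$, we have
\[
v_j=\delta^*(BHe_j)=(HBx)_j-\sum_{k,l}B_{kl}\,\varphi_{klj}-\sum_{k,l,r}H_{jl}H_{kr}\,u_{klr}=D_jw,
\]
where $w=x\cdot\nabla u-u-\langle H,B\rangle$. So the Jacobian matrix $N:=(\partial_kv_j)_{j,k}$ equals $(D^2w)H^{-1}$. Consequently, $H^{-1/2}NH^{1/2}$ and $H^{-1/2}QH^{1/2}$ are both symmetric, and $\tr[(N-Q)^2]\ge0$.

\begin{prop}\label{p:square}
We have
\begin{equation}\label{eq:square}
\E\,\tr[N^2]=\E\langle\nabla^2V,SH^{-1}S\rangle+\E\,\tr[(N-Q)^2]+\E\,\Theta,
\end{equation}
where $\Theta$ is a nonnegative function satisfying
\begin{equation}\label{eq:DQ}
|DQ|^2\le\tfrac92\,\|H\|^2\,\|H^{-1}\|\,\Theta .
\end{equation}
\end{prop}

\begin{proof}
We compute $\mathcal E:=\sum_j\E[\delta^*(Be_j)\,v_j]$ in three ways. Since $\delta^*$ is the adjoint of $D$,
\[
\mathcal E=\E\sum_{i,j}B_{ij}D_iv_j=\E\,\tr[NQ].
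\]
By \eqref{eq:bz}, applied to $Be_j$ and $BHe_j$,
\[
\mathcal E=\E\,\tr[Q^2]+\E\,\Theta_1,\qquad \Theta_1:=\sum_{i,j,k}D_kB_{ij}\,D_i(BH)_{kj}.
\]
By \eqref{eq:bx}, applied to $Qe_j$ and $Se_j$,
\[
\mathcal E=\E\langle\nabla^2V,SH^{-1}S\rangle+\E\,\Theta_2,\qquad \Theta_2:=\sum_{i,j,k}\partial_kQ_{ij}\,\partial_iS_{kj}.
\]
Adding the last two formulas and subtracting twice the first gives \eqref{eq:square}, with $\Theta:=\Theta_1+\Theta_2$.

The scalars $\Theta_1,\Theta_2$ are unchanged by a linear change of coordinates $x\mapsto Ax$, $z\mapsto A^{-\top}z$. So, at a given point, we may assume that $H=\id$ and $B=\mathrm{diag}(b_1,\dots,b_n)$. At that point,
\[
\Theta_1=\sum_{i,j,k}u_{ijk}\,(u_{ijk}+b_k\varphi_{ijk}),\qquad
\Theta_2=\sum_{i,j,k}(u_{ijk}+b_j\varphi_{ijk})\big(u_{ijk}+(b_j+b_k)\varphi_{ijk}\big).
\]
Both tensors are symmetric, so in the sum we may replace $b_j(b_j+b_k)\varphi_{ijk}^2$ by $\frac12(b_j+b_k)^2\varphi_{ijk}^2$. This gives
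\[
\Theta=\frac12\sum_{i,j,k}P_{ijk}^2,\qquad P_{ijk}:=2u_{ijk}+(b_j+b_k)\,\varphi_{ijk}.
\]
In the same coordinates,
\[
D_kQ_{ij}=u_{ijk}+b_j\varphi_{ijk}=\tfrac12(P_{ijk}+P_{kij}-P_{jki}),
\]
so $|DQ|^2\le\frac92\Theta$. Up to a rotation, these coordinates come from $A=H^{-1/2}$, which turns $Q$ into $AQA^{-1}$ and $D$ into $AD$. Going back to the original coordinates gives \eqref{eq:DQ}.
\end{proof}

\begin{lem}\label{l:dense}
The functions $\psi_u$, $u\in C_c^\infty(\R^n)$, are dense in the orthogonal complement of the affine functions in $L^2(\mu)$.
\end{lem}

\begin{proof}
Let $G\in L^2(\mu)$ be orthogonal to every $\psi_u$. We must show that $G$ is affine. The operator $u\mapsto\psi_u$ has smooth coefficients, is symmetric by \eqref{eq:psi}, and is elliptic, with principal symbol $(H\zeta\cdot\zeta)^2$. So $G$ is smooth, and $\E\langle H\nabla^2u\,H,\nabla^2G\rangle=0$ for all $u\in C_c^\infty$.

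Let $\eta(x)=\eta_0(x/R)$, where $R\ge1$ and $0\le\eta_0\le1$ is a fixed cut-off function equal to $1$ near the origin. Take $u=\eta^4G$. As $H$ is bounded above and below, we get
\begin{equation}\label{eq:cut}
\|\eta^2\nabla^2G\|_2\le C\big(R^{-1}\|\eta\nabla G\|_2+R^{-2}\|G\|_2\big),
\end{equation}
with $C$ independent of $R$. Since $|\nabla V|\le CR$ on the support of $\eta$, we also have
\[
\|\eta\nabla G\|_2^2=\E[G\,\delta(\eta^2\nabla G)]\le C\,\|G\|_2\big(\|\eta^2\nabla^2G\|_2+R\,\|\eta\nabla G\|_2\big).
\]
The two inequalities give $\|\eta\nabla G\|_2\le CR\,\|G\|_2$. Then \eqref{eq:cut} shows that $\nabla^2G\in L^2(\mu)$. The Poincar\'e inequality for the strongly log-concave measure $\mu$ gives $\nabla G\in L^2(\mu)$. Letting $R\to\infty$ in \eqref{eq:cut}, we conclude that $\nabla^2G=0$.
\end{proof}

\subsection{Proof of \eqref{eq:conc} in Theorem~\ref{t:reg}}\label{ss:conc}

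Let $F:=\partial_tV_t|_{t=0}=\sum_ia_i\,x\cdot\nabla g_i$, and let $F^\perp$ be its projection in $L^2(\mu)$ onto the orthogonal complement of the affine functions. The $t$-derivative at $0$ of the logarithm of the density of $\mu_t$ is $-F$ plus an affine function. It is also orthogonal to affine functions, because the mass and the barycenter of $\mu_t$ do not move. So it equals $-F^\perp$:
\begin{equation}\label{eq:dmu}
\frac d{dt}\Big|_{t=0}\int\chi\,d\mu_t=-\E[\chi\,F^\perp].
\end{equation}
Differentiating $J'(t)=-\int\partial_tV_t\,d\mu_t$ and using \eqref{eq:stein}, we find
\begin{align*}
-J''(0)&=\sum_ia_i^2\,\E\big[\nabla^2g_i\,x\cdot x+x\cdot\nabla g_i\big]-\|F^\perp\|_2^2\\
&=\sum_ia_i^2\,\E\langle\nabla^2g_i,\,x\otimes x+H\rangle-\|F^\perp\|_2^2 .
\end{align*}
Now let $u\in C_c^\infty$. By \eqref{eq:psi},
\[
\E[\psi_uF^\perp]=\E[v\cdot\nabla F]=\sum_ia_i\,\E\big[\nabla^2g_i\,x\cdot v+v\cdot\nabla g_i\big]=\sum_ia_i\,\E\langle\nabla^2g_i,\,x\otimes v+S\rangle .
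\]
By \eqref{eq:bx}, \eqref{eq:square} and \eqref{eq:hessV},
\[
\E\,\psi_u^2=\sum_i\E\langle\nabla^2g_i,\,v\otimes v+SH^{-1}S\rangle+\E\,\tr[(N-Q)^2]+\E\,\Theta .
\]
The last three formulas combine into
\begin{equation}\label{eq:key}
\begin{split}
-J''(0)+\|F^\perp-\psi_u\|_2^2={}&\sum_i\E\big\langle\nabla^2g_i,\,(v-a_ix)\otimes(v-a_ix)\big\rangle\\
&+\sum_i\E\big\langle\nabla^2g_i,\,(S-a_iH)H^{-1}(S-a_iH)\big\rangle\\
&+\E\,\tr[(N-Q)^2]+\E\,\Theta .
\end{split}
\end{equation}
Every term on the right is nonnegative. By Lemma~\ref{l:dense}, $\|F^\perp-\psi_u\|_2$ can be made arbitrarily small. This proves \eqref{eq:conc}.

\subsection{Proof of \eqref{eq:rigid} in Theorem~\ref{t:reg}}

If $|J''(0)|$ is small, then \eqref{eq:key} and \eqref{eq:DQ} force $Q$ to be nearly constant. To use this we need bounds on $H$ that do not involve $\alpha$ and $\beta$. In this subsection, $c$ and $C$ depend only on $(n,\kappa)$ and on the subscripts shown. We use the standard fact that a centered log-concave probability measure with $\kappa^{-1}\id\le\Sigma_0\le\kappa\,\id$ has density at most $C$, and satisfies $\E|x|^r\le C_r$ and $\E(x\cdot\zeta)_+\ge c|\zeta|$ for all $\zeta\in\R^n$. Bounds like the first item below go back to \cite{Kl}.

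\begin{lem}\label{l:H}
\begin{enumerate}
\item For every $r\ge1$, $\E\|H\|^r\le C_r$.
\item For $R>0$, the set $\Omega_R:=\{z\,;\ \varphi(z)<\varphi(0)+R\}$ is convex, has diameter at most $C_R$ and has measure at least $1-n/R$. On this set, $\|H^{-1}\|\le C_R\|H\|^{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\theta\in\s$. Put $\sigma=H\theta\cdot\theta$, $D_\theta=\theta\cdot D$ and $\Gamma=\nabla\sigma\cdot D\sigma$. For $\rho\in C_c^\infty$, compare \eqref{eq:bz} for $Y=Y'=\rho\,\theta$ with \eqref{eq:bx} for $Y=Y'=\rho H\theta$. The left-hand sides agree and the terms $(D_\theta\rho)^2$ cancel. Since $\nabla^2V\ge0$, we are left with
\[
\E\Big[2\rho\,\nabla\rho\cdot D\sigma+\rho^2\,\tr\big[(H^{-1}D_\theta H)^2\big]\Big]\le\E[\rho^2\sigma].
\]
As $D\sigma=(D_\theta H)\theta$, the trace is at least $\Gamma/\sigma$, by the Cauchy-Schwarz inequality. Take $\rho=\eta\,\sigma^{r/2}$, with $\eta$ as in Lemma~\ref{l:dense}, and let its radius tend to infinity. The term containing $\nabla\eta$ is absorbed because $H$ is bounded, and we obtain
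\[
(r+1)\,\E[\sigma^{r-1}\Gamma]\le\E\,\sigma^{r+1}.
\]
Let $A=\E[(x\cdot\theta)^2\sigma^r]$. Integration by parts in $z$ gives $A=\E\,\sigma^{r+1}+r\,\E[(x\cdot\theta)\,\sigma^{r-1}D_\theta\sigma]$. Since $(D_\theta\sigma)^2\le\sigma\Gamma$, it follows that
\[
\E\,\sigma^{r+1}\le A+\big(rA\;\E\,\sigma^{r+1}\big)^{1/2},
\]
and so $\E\,\sigma^{r+1}\le(r+2)A$. By H\"older's inequality, $\|\sigma\|_{r+1}\le(r+2)\|(x\cdot\theta)^2\|_{r+1}$. Summing over an orthonormal basis proves the first item.

For the second, let $\varphi_0=\varphi-\varphi(0)$. This function and its Legendre transform $\varphi_0^*$ are nonnegative, and
\[
\E\,\varphi_0(z)+\E\,\varphi_0^*(x)=\E[x\cdot z]=n .
\]
Markov's inequality gives the bound on the measure. For fixed $\zeta$ we have $\varphi_0(\zeta)+\varphi_0^*(x)\ge(x\cdot\zeta)_+$, and integrating in $x$ gives $\varphi_0(\zeta)\ge c|\zeta|-n$. This bounds the diameter, and shows that $e^{\varphi(0)}=\int e^{-\varphi_0}\le C$. By \eqref{eq:MA}, $\det H\ge c\,e^{-R}$ on $\Omega_R$, and the last claim follows.
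\end{proof}

Let $\tau\in(0,1)$, choose $u$ with $\|F^\perp-\psi_u\|_2\le\tau$, and put $\Delta:=|J''(0)|+\tau^2$. The right-hand side of \eqref{eq:key} is at most $\Delta$. By \eqref{eq:stein}, $\E\langle\nabla^2V,H\rangle=\E[x\cdot\nabla V]=n$. Since $SH^{-1}S\le2(S-a_iH)H^{-1}(S-a_iH)+2a_i^2H$, we get
\[
\E\langle\nabla^2V,SH^{-1}S\rangle\le2\Delta+2\kappa^2n .
\]
By \eqref{eq:square}, $\E\,\tr[N^2]\le C(1+\Delta)$, and hence $\E\,\tr[Q^2]\le C(1+\Delta)$. Now $|S|\le\|H\|\,\tr[Q^2]^{1/2}$, so Lemma~\ref{l:H} and H\"older's inequality give
\begin{equation}\label{eq:S}
\E|S|\le C\sqrt{1+\Delta},\qquad \E\big[1_{\Omega_R^c}|S|\big]\le CR^{-1/4}\sqrt{1+\Delta}.
\end{equation}

Let $\bar Q$ be the average of $Q$ over $\Omega_R$ for Lebesgue measure in $z$. On a convex domain, the $L^{3/2}$ Poincar\'e inequality holds with a constant depending only on $n$ and the diameter. Also, $e^{-\varphi}$ varies by a factor at most $e^R$ on $\Omega_R$. Using \eqref{eq:DQ}, H\"older's inequality and Lemma~\ref{l:H}, we find
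\[
\|1_{\Omega_R}(Q-\bar Q)\|_{3/2}\le C_R\,\|1_{\Omega_R}DQ\|_{3/2}\le C_R\,(\E\,\Theta)^{1/2}\le C_R\sqrt\Delta .
\]
Put $d:=\E|S-\bar QH|$. Recall that $S=QH$. Splitting the integral according to $\Omega_R$ gives
\[
d\le C_R\sqrt\Delta+CR^{-1/4}\big(\sqrt{1+\Delta}+|\bar Q|\big).
\]
Since $\E H=\Sigma_0$, we have $|\E S-\bar Q\Sigma_0|\le d$, and so $|\bar Q|\le\kappa(\E|S|+d)$. For large $R$ the resulting term in $d$ can be absorbed on the left. Choosing $R$ in terms of $\varepsilon$, we obtain
\begin{equation}\label{eq:d}
d\le\varepsilon+C_\varepsilon\Delta .
\end{equation}

Affine functions contribute nothing to \eqref{eq:rigid}, so we may assume that $\chi(0)=0$ and $\nabla\chi(0)=0$. By \eqref{eq:dmu}, \eqref{eq:psi} and \eqref{eq:stein},
\[
\frac d{dt}\Big|_{t=0}\int\chi\,d\mu_t=-\E\langle S,\nabla^2\chi\rangle+O(\tau)=-\E[\bar Qx\cdot\nabla\chi]+O(d+\tau).
\]
The first equality, applied to quadratic functions, gives $\Sigma_0'=-2\,\E S+O(\tau)$. Therefore $|M_0|\le C\sqrt{1+\Delta}$, by \eqref{eq:S}, and $M_0=-\bar Q+O(d+\tau)$. So the left-hand side of \eqref{eq:rigid} is $O(d+\tau)$. We use \eqref{eq:d}, let $\tau\to0$ and rescale $\varepsilon$. The proof of Theorem~\ref{t:reg} is complete.

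\section{Proof of Theorem~\ref{t:dil}, Theorem~\ref{t:logBM} and Theorem~\ref{t:eq}}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:dil}}

Put $F_t(x)=\prod_if_i(e^{t_i}x)$. As noted in Section~\ref{s:laplace}, we may assume that each $f_i$ is maximal at the origin. Then $F_t(x)\le F_0(e^{\min_it_i}x)$, so $F_t\in\mathcal C$ for every $t$.

Changing $f_i$ on a null set, we may assume that $g_i=-\log f_i$ is lower semi-continuous. Convolve the Moreau envelope $\inf_y\{g_i(y)+k|x-y|^2\}$ with an even smooth probability density supported in the ball of radius $1/k$, and add $|x|^2/k$. The resulting function $g_i^k$ is smooth and strongly convex, with bounded Hessian. It converges to $g_i$ off the boundary of $\{g_i<\infty\}$. By \eqref{eq:conc}, the function $t\mapsto\log\I\big(\exp(-\sum_ig_i^k(e^{t_i}x))\big)$ is concave on every line of $\R^m$. By Fact~\ref{f:cfl} it converges pointwise to $\log\I(F_t)$, which is therefore concave.

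\subsection{Proof of Theorem~\ref{t:logBM}}\label{ss:wulff}

We prove slightly more: if $h>0$ and $\omega$ are continuous on $\s$ and $K_t=[he^{t\omega}]$, then
\begin{equation}\label{eq:J}
J(t):=\log\V_f(K_t)\quad\text{is concave on }\R .
\end{equation}
The theorem is the case $h=h_{K_0}$, $\omega=\log(h_{K_1}/h_{K_0})$.

Let $(\theta_i)$ be a dense sequence in $\s$, and let $g^k$ approximate $-\log f$ as above. Set
\[
V_t^k(x):=g^k(x)+\sum_{i=1}^k\gamma_k\Big(e^{-t\omega(\theta_i)}\frac{x\cdot\theta_i}{h(\theta_i)}\Big),\qquad \gamma_k(s):=\log\big(1+e^{k(s-1)}\big).
\]
This is a family of the type considered in Section~\ref{s:moment}, with $|a_i|\le\|\omega\|_\infty$. Let $t_k\to t$. If $x$ is interior to $K_t$, then the sum in $V^k_{t_k}(x)$ is eventually at most $ke^{-ck}$, for some $c>0$. If $x\notin K_t$, then one of its terms tends to infinity. Hence
\begin{equation}\label{eq:conv}
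e^{-V^k_{t_k}}\longrightarrow f\,1_{K_t}\quad\text{almost everywhere}.
\end{equation}
By Fact~\ref{f:cfl}, $J$ is the pointwise limit of the concave functions $J_k(t):=\log\I(e^{-V^k_t})$, and \eqref{eq:J} follows.

\subsection{Proof of Theorem~\ref{t:eq}}

Suppose first that $K_0=\sum A_j$ and $K_1=\sum c_jA_j$ have dilated summands. H\"older's inequality gives $\sum c_j^\lambda A_j\subset K_\lambda$. The reverse inclusion follows by using only those directions $\theta$ that are orthogonal to all but one of the $E_j$. So $K_\lambda$ is a linear image of $K_0$, and equality follows from \eqref{eq:inv}.

Conversely, suppose that equality holds for some $\lambda\in(0,1)$. We keep the notation of Section~\ref{ss:wulff}, with $f\equiv1$, $h=h_{K_0}$ and $\omega=\log(h_{K_1}/h_{K_0})$. The concave function $J$ is then affine on $[0,1]$.

\medskip
\emph{Step 1: the measure $\nu_{K_t}$ is constant.} By \eqref{eq:J} and Fact~\ref{f:var}, the functional $\phi\mapsto\log\V([e^\phi])$ is concave and G\^ateaux differentiable on $C(\s)$. It is affine on the segment $\{\log h+t\omega\,;\ 0\le t\le1\}$. Its tangent hyperplane at an interior point of the segment therefore supports it along the whole segment, and its derivative is constant there. So $\nu_{K_t}=\nu$ does not depend on $t\in[0,1]$. By Fact~\ref{f:var},
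\begin{equation}\label{eq:pit}
\int G\,d\pi_{K_t}=\int G\Big(e^{-t\omega(\theta)}\frac{\theta}{h(\theta)}\Big)\,d\nu(\theta).
\end{equation}

\emph{Step 2: the bodies move by linear maps.} Let $\mu_t^k$, $\Sigma_t^k$ and $M_t^k$ be associated with $V_t^k$ as in Section~\ref{s:moment}. Let $\mu_t:=\mu_{1_{K_t}}$, with covariance $\Sigma_t$. By \eqref{eq:conv} and \eqref{eq:mom}, $\int\chi\,d\mu_t^k$ converges to $\int\chi\,d\mu_t$ uniformly on $[0,1]$ for every continuous $\chi$ of polynomial growth, and the limit is continuous in $t$. In particular, Theorem~\ref{t:reg} applies with a single $\kappa$ for all large $k$ and all $t\in[0,1]$.

The functions $J_k$ are concave and converge to an affine function on $[0,1]$, so
\[
\int_{1/3}^{2/3}|J_k''|=J_k'(1/3)-J_k'(2/3)\longrightarrow0 .
\]
Hence $(M^k)$ is bounded in $L^2(1/3,2/3)$, and a subsequence converges weakly to some $M$. Since $M_t^k\Sigma_t^k$ is symmetric, so is $M_t\Sigma_t$ for almost every $t$. Integrate \eqref{eq:rigid} in time, let $k\to\infty$, and then let $\varepsilon\to0$. For $t\in[1/3,2/3]$ and smooth $\chi$ with bounded Hessian, we get
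\[
\int\chi\,d\mu_t-\int\chi\,d\mu_{1/3}=\int_{1/3}^t\int M_rx\cdot\nabla\chi\,d\mu_r\,dr .
\]
Let $T_t$ solve $T_t'=M_tT_t$, with $T_{1/3}=\id$. Taking $\chi=e^{i\zeta\cdot x}$, we see that the characteristic function of $\mu_t$, evaluated at $T_t^{-\top}\zeta$, is absolutely continuous in $t$ with zero derivative. So $\mu_t=(T_t)_\#\mu_{1/3}$. Passing to supports, $K_t=T_tK_{1/3}$.

\medskip
\emph{Step 3: the splitting.} Fix $t\in(1/3,2/3)$ such that $T$ is differentiable at $t$, $T_t'=M_tT_t$, and $M_t\Sigma_t$ is symmetric. Write $M=M_t$ and $\pi=\pi_{K_t}$. For $G\in C^1(\R^n\setminus\{0\})$, we differentiate $\int G\,d\pi_{K_t}$ once by means of \eqref{eq:pit}, and once by means of \eqref{eq:equiv} and Step~2. This gives
\begin{equation}\label{eq:two}
\int\omega\Big(\frac y{|y|}\Big)\,y\cdot\nabla G(y)\,d\pi(y)=\int M^\top y\cdot\nabla G(y)\,d\pi(y).
\end{equation}
The matrix $M^\top$ is self-adjoint for the scalar product $(y,y')=\Sigma_ty\cdot y'$. Take $G(y)=(M^\top y,y)/(y,y)$. The left-hand side of \eqref{eq:two} vanishes by homogeneity, while
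\[
M^\top y\cdot\nabla G(y)=2\,\frac{(M^\top y,M^\top y)(y,y)-(M^\top y,y)^2}{(y,y)^2}\ge0 .
\]
So $\pi$-almost every $y$ is an eigenvector of $M^\top$. Taking arbitrary $1$-homogeneous $G$ in \eqref{eq:two} then identifies the eigenvalue as $\omega(y/|y|)$. By continuity,
\[
M^\top\theta=\omega(\theta)\,\theta\qquad\text{for all }\theta\in\supp(\nu).
\]
The matrix $M$ is diagonalizable over $\R$. Let $\lambda_1,\dots,\lambda_\ell$ be its distinct eigenvalues and $E_1,\dots,E_\ell$ its eigenspaces, and write $x=\sum x_j$ accordingly. For each $\theta\in\supp(\nu)$ there is an index $j$ with $\omega(\theta)=\lambda_j$ and $x\cdot\theta=x_j\cdot\theta$. By Step~1 and \eqref{eq:supp}, the bodies $K_0$ and $K_1$ are defined by the constraints $x_j\cdot\theta\le h(\theta)$ and $x_j\cdot\theta\le e^{\lambda_j}h(\theta)$ respectively, for $\theta\in\supp(\nu)$. With $A_j=K_0\cap E_j$, this means that $K_0=\sum A_j$ and $K_1=\sum e^{\lambda_j}A_j$.

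\section{Applications and open questions}\label{s:appl}

\subsection{Centered bodies}

\begin{proof}[Proof of Corollary~\ref{c:centered}]
We have $\vol(K_\lambda)\ge\V(K_\lambda)$, and $\vol(K_i)=\V(K_i)$ for $i=0,1$. So \eqref{eq:logBM} follows from Theorem~\ref{t:logBM}, and equality forces dilated summands by Theorem~\ref{t:eq}. Conversely, for dilated summands we saw that $K_\lambda=\sum c_j^\lambda A_j$, which gives equality.

By Fact~\ref{f:var}, inequality \eqref{eq:logM} reads $J'(0)\ge J(1)-J(0)$ for the concave function $J(t)=\log\V(K_t)$. Equality holds exactly when $J$ is affine on $[0,1]$, and Theorem~\ref{t:eq} applies again.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:unique}]
If $p=0$, the total masses show that the volumes agree. Exchanging $K_0$ and $K_1$ then changes the sign of the left-hand side of \eqref{eq:logM}, so \eqref{eq:logM} is an equality.

If $0<p<1$, Jensen's inequality and \eqref{eq:logM} give
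\[
\frac{\vol(K_1)}{\vol(K_0)}=\int\Big(\frac{h_{K_1}}{h_{K_0}}\Big)^pd\nu_{K_0}\ge\Big(\frac{\vol(K_1)}{\vol(K_0)}\Big)^{p/n}.
\]
So $\vol(K_1)\ge\vol(K_0)$, and by symmetry the volumes are equal. Equality in Jensen's inequality gives $h_{K_1}=h_{K_0}$ on $\supp(\nu_{K_0})$. By \eqref{eq:supp}, $K_1\subset K_0$, and hence $K_1=K_0$.
\end{proof}

\subsection{Log-concave measures and Santal\'o points}

\begin{proof}[Proof of Corollary~\ref{c:GZ}]
We adapt the argument of \cite{LMNZ}. Translate so that the common barycenter is the origin, and let $f$ be the density of $\mu$. Then $K_0,K_1\in\K$, the function $f$ is positive near the origin, and $\V_f(K_i)=\mu(K_i)$ for $i=0,1$. For $K\in\K$ and $0<c\le1$ we have
\[
\V_f(cK)=c^n\,\I\big(f(c\,\cdot)\,1_K\big)\ge c^n\,\V_f(K),
\]
because in computing $\V_f$ we may assume that $f$ is maximal at the origin.

For $s\in(0,1)$, let $c=\big(\frac{1-\lambda}{1-s}\big)^{1-s}\big(\frac\lambda s\big)^s$. The arithmetic-geometric mean inequality gives $c\le1$ and $(1-\lambda)K_0+\lambda K_1\supset cK_s$. With $m_i=\mu(K_i)^{1/n}$, Theorem~\ref{t:logBM} yields
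\[
\mu\big((1-\lambda)K_0+\lambda K_1\big)^{1/n}\ge\V_f(cK_s)^{1/n}\ge c\,m_0^{1-s}m_1^s .
\]
For $s=\lambda m_1/((1-\lambda)m_0+\lambda m_1)$, the right-hand side equals $(1-\lambda)m_0+\lambda m_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sant}]
Let $f_i$ be the $q$-th power of the Laplace transform of the density of $X_i$. It is log-concave and positive near the origin, and $\prod_if_i(e^{t_i}y)=(L\rho_t(y))^q$. Hence
\[
\sup_z\|L(\tau_z\rho_t)\|_{L^q(\R^n)}=\I\big((L\rho_t)^q\big)^{1/q}.
\]
The infimum $\I((L\rho_t)^q)$ is finite by \cite[Proposition 1.3]{CFL}, so Theorem~\ref{t:dil} applies. For the second claim, take $f_i=e^{-h_{A_i}}$ and use $\I(e^{-h_A})=n!\,\inf_z\vol((A-z)^\circ)$.
\end{proof}

\subsection{Open questions}

The constants in \eqref{eq:rigid} depend on the dimension and on $\varepsilon$, and we made no attempt to control them. The remainder in \eqref{eq:key}, on the other hand, is exact. Can it be turned into a sharp stability estimate for \eqref{eq:logBM}?

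Theorem~\ref{t:eq} treats only the weight $f\equiv1$. We leave open the equality cases of Theorem~\ref{t:dil}, and those of Theorem~\ref{t:logBM} for a general weight.

Finally, Corollary~\ref{c:unique} says nothing about existence. By \eqref{eq:J} and \eqref{eq:first}, solving $\nu_K=\nu$ is a concave maximization problem. The cone-volume measures of centered bodies are, up to normalization, those $\nu$ for which a solution has $\xi_K=0$. It would be interesting to express this condition directly in terms of $\nu$.

\end{document}
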